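# Optimal quenched Berry–Esseen exponents and sharp slowdown for ballistic random walks in random environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a random walk in a uniformly elliptic i.i.d. environment on $\mathbb Z^d$, $d\ge2$, under Sznitman's condition (T). We show that the quenched central limit theorem holds at rate $n^{-1/4+o(1)}$ for $d=2$ and $n^{-1/2+o(1)}$ for $d\ge3$, and that these exponents are optimal. We also show that the annealed probability of linear slowdown is at most $C\exp(-c(\log n)^d)$. For plain nestling walks this matches Sznitman's lower bound up to the constant in the exponent, and we prove the matching quenched bound as well. This settles Berger's conjecture in dimension two, and removes the loss in the exponent from the bounds of Berger ($d\ge4$) and Peretz ($d=3$).

## 1. Introduction

Let $d\ge2$. An environment $\omega$ assigns to each $x\in\mathbb Z^d$ a probability vector $\omega(x,\cdot)$ on the $2d$ unit steps. Under $P$, with expectation $E$, these vectors are i.i.d. and all their entries are at least some $\kappa>0$. We write $P^x_\omega$ for the quenched law of the walk $X$ started at $x$, and $\mathbb P^x=P\otimes P^x_\omega$ for the annealed law. The superscript $0$ is omitted, and $|\cdot|$ is the supremum norm.

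*Condition (T)* requires that, for all $\ell$ in some nonempty open set of directions and all $b>0$, the annealed probability of leaving $\{-bL<x\cdot\ell<L\}$ through the back decays exponentially in $L$. It is equivalent to a polynomial condition on one finite box [BDR, GR]. Under (T), $X_n/n\to v\ne0$, and $(X_n-nv)/\sqrt n$ converges to a nondegenerate Gaussian law $\mathcal N_\Sigma$. The convergence holds under $\mathbb P$ [S2], and under $P_\omega$ for almost every $\omega$ [RS, BZ].

### Previous results

**Rates.** For $d=1$, Ahn and Peterson [AP] proved polynomial rates in the quenched CLT. Their rate for the position is at best $n^{-1/4+\varepsilon}$. They later showed that their rates for hitting times are optimal [AP2]. As they point out, their method is restricted to one dimension. Annealed Berry–Esseen bounds are due to Guo and Peterson [GP]. For random conductances see [Mo, AN].

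For ballistic walks with $d\ge2$, the variance estimates of [RS, BZ] give polynomial error bounds, as do the comparisons of quenched and annealed laws in [Be, BCR] for $d\ge4$. To my knowledge the optimal exponent was not known in any dimension $d\ge2$.

**Slowdown.** The walk is *plain nestling* if $0$ is interior to the convex hull of the support of the local drift. In that case Sznitman [S1, S2, S3] showed, for small $\varepsilon>0$ and large $n$, that
$$\mathbb P(|X_n-nv|>\varepsilon n)\ge e^{-C(\log n)^d},\qquad P_\omega(|X_n-nv|>\varepsilon n)\ge\exp\big(-ne^{-c(\log n)^{1/d}}\big)\quad\text{a.s.}\tag{1.1}$$
These bounds come from a single ball in which all drifts point inwards. The problem is whether any other mechanism slows the walk more efficiently. The best annealed upper bounds had the form $\exp(-(\log n)^\alpha)$, with the following exponents.

| Dimension | Exponent | Source |
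|---|---|---|
| $d\ge2$ | any $\alpha<2d/(d+1)$ | Sznitman [S2, S3] |
| $d\ge4$ | any $\alpha<d$ | Berger [Be] |
| $d=3$ | any $\alpha<3$ | Peretz [Pe] |

Drewitz and Ramírez [DR] proved corresponding quenched exit estimates for $d\ge4$. Berger conjectured that his bound also holds for $d=2$, and noted that this case needs a new idea.

### New results

Let $\mathcal C$ consist of all half-spaces and all axis-parallel boxes, bounded or not. Put
$$\Delta_n(\omega)=\sup_{G\in\mathcal C}\Big|P_\omega\Big(\frac{X_n-nv}{\sqrt n}\in G\Big)-\mathcal N_\Sigma(G)\Big|.$$
Let $\alpha_2=1/4$, and $\alpha_d=1/2$ for $d\ge3$. All three theorems assume $d\ge2$ and (T).

**Theorem 1 (rate in the quenched CLT).** For all $\varepsilon,q>0$ there is $C$ such that, for all $n$:

(a) $P(\Delta_n>n^{-\alpha_d+\varepsilon})\le Cn^{-q}$. In particular, $\Delta_n\le n^{-\alpha_d+o(1)}$ almost surely.

(b) $P\big(\max_xP_\omega(X_n=x)>n^{-d/2+\varepsilon}\big)\le Cn^{-q}$.

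The exponent in (a) is optimal:

(c) $\Delta_n\ge cn^{-1/2}$ for every $\omega$. For $d=2$ there are laws satisfying (T), with arbitrarily weak disorder, for which $\|\Delta_n\|_{L^2(P)}=n^{-1/4+o(1)}$.

**Theorem 2 (traps).** If $\ell\cdot v>0$, there are $c,C>0$ such that for all $L\ge1$,
$$P\Big(P_\omega(X_t\cdot\ell\ge0\text{ for all }t)\le e^{-L}\Big)\le Ce^{-cL^d}.$$

**Theorem 3 (slowdown).** Let $\tau_1$ be the first regeneration time, defined in Section 2. For every $\varepsilon>0$ there are $c,C>0$ such that:

(a) $\mathbb P(\tau_1>n)\le Ce^{-c(\log n)^d}$ for all $n$.

(b) $\mathbb P(|X_n-nv|>\varepsilon n)\le Ce^{-c(\log n)^d}$ for all $n$.

(c) Almost surely, $P_\omega(|X_n-nv|>\varepsilon n)\le\exp\big(-ne^{-C(\log n)^{1/d}}\big)$ for all large $n$.

Thus both bounds in (1.1) are sharp, up to the values of the constants, in every dimension $d\ge2$. We do not identify these constants or the factors $n^{o(1)}$ in Theorem 1.

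Section 7 shows that the main estimate of the recent preprint [OAI] implies (T). Granting that preprint, all three theorems hold under directional transience alone. Nothing else here depends on it.

### Method

We expose the environment site by site, as in [BS, Be, RS]. Any power saving in the number of intersections of two walks makes the resulting heat kernel estimate improve itself until it is optimal. This gives Theorem 1.

For Theorem 2 we regard minus the logarithm of a quenched crossing probability as a passage time. We show that blocks of width $K$ and length $K^2$ have passage times with exponential moments up to order $K^\delta$. We then average over a fan of chains of growing blocks. The fan contains fewer and fewer independent blocks, and the factor $K^\delta$ compensates for this.

Gaining a volume-order exponent from disjoint routes is an idea of Kesten [Ke], and disjoint tubes also appear in Sznitman's work. The stopping argument in Step 3 of Lemma 5.2 has a half-space counterpart in [OAI, Section 2].

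## 2. Notation and known facts

Constants $c,C>0$ may depend on the law of the environment and may change from line to line. We write $\|\cdot\|_p$ for the $L^p(P)$ norm.

After permuting and reflecting coordinates, assume $v_1=|v|$. The *level* of $x$ is $x_1$. Define $\pi x\in\mathbb R^{d-1}$ by
$$x=(x_1/v_1)v+(0,\pi x).$$
Then $\pi v=0$ and $|\pi x|\le2|x|$. Let $T_k$ be the hitting time of level $k$, $H_z$ the hitting time of $z$, and $D$ the first time the walk is below its starting level. Put
$$Z(x)=P^x_\omega(D=\infty),\qquad\mathcal F_k=\sigma(\omega(x,\cdot):x_1<k),$$
$$\mathbb L=\{(t,x)\in\mathbb Z^{1+d}:t+x_1+\dots+x_d\text{ is even}\}.$$

A time $t\ge1$ is a *regeneration time* if $X_s\cdot e_1<X_t\cdot e_1\le X_{s'}\cdot e_1$ whenever $s<t\le s'$. These times $\tau_1<\tau_2<\cdots$, with $\tau_0=0$, cut the path into *pieces*. The *radius* of a piece is its largest distance from its starting point. We use three known facts.

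**(F1)** [SZ, S2] All $\tau_k$ are finite and $\mathbb P(D=\infty)>0$. Put $\hat{\mathbb P}^x=\mathbb P^x(\cdot\mid D=\infty)$. For $k\ge1$, given the path up to $\tau_k$ and the environment below the level of $X_{\tau_k}$, the path $X_{\tau_k+\cdot}-X_{\tau_k}$ has law $\hat{\mathbb P}$. In particular the recentred pieces are independent, and under $\hat{\mathbb P}$ they are i.i.d.

**(F2)** [S2] The radius of a piece has an exponential moment, and its duration has all moments. With $\mu=\hat{\mathbb E}\tau_1$, we have $v=\hat{\mathbb E}X_{\tau_1}/\mu$, and $\mu\Sigma$ is the $\hat{\mathbb P}$-covariance of $X_{\tau_1}-\tau_1v$. The annealed invariance principle holds with the nondegenerate covariance $\Sigma$.

**(F3)** [RS, Section 7] There is $b\in(0,1)$ with the following property. If $X,X'$ start at $0$ and are conditionally independent in the same environment, the annealed mean of $\#(X[0,n)\cap X'[0,n))$ is at most $Cn^{1-b}$. The moment hypothesis of [RS] holds by (F2).

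We have the deterministic inequality
$$|X_n-nv|\le\max_{k\le n}|X_{\tau_k}-\tau_kv|+2\max_{k\le n}(\tau_{k+1}-\tau_k).\tag{2.1}$$
Since also $T_N\le\tau_N$, standard bounds for independent sums give
$$\mathbb E|X_n-nv|^p\le C_pn^{p/2},\qquad\mathbb P\Big(\max_{t\le T_N}|X_t|>s\Big)\le Ce^{-cs}\quad(s\ge CN).\tag{2.2}$$
These bounds also hold under $\hat{\mathbb P}$.

## 3. Concentration of quenched expectations

**Lemma 3.1.** Let $I_N=\sum_zP_\omega(H_z<T_N)^2$. There is $\gamma\in(0,1/4)$ such that
$$P(I_N>N^{1-2\gamma})\le Ce^{-N^\gamma}.$$

*Proof.* Let $\mathbb P^{x,y}$ be the annealed law of two walks in a common environment, and set $Y_k=\#(X[0,T_k)\cap X'[0,T'_k))$. For two walks from $0$, the quenched mean of $Y_N$ is $I_N$.

By (2.2), $\mathbb E^{0,0}Y_N^2\le CN^{2d}$, and $\mathbb P(T_N>2N/v_1)$ decays faster than any power. So (F3) gives $EI_N\le CN^{1-b}$. By Cauchy–Schwarz, $\mathbb E^{x,y}Y_N\le CN^{1-b}$ for all $x,y$ at level $0$.

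By ergodicity, almost surely some site at level $0$ has $Z>0$. By ellipticity, all of them do. Choosing $c$ with $P(Z(0)\ge c)\ge3/4$, we get $E[Z(x)Z(y)]\ge c^2/2$. Hence for $\lambda=C'N^{1-b}$ with $C'$ large,
$$\mathbb P^{x,y}(D=D'=\infty,\ Y_N\le\lambda)\ge c_0>0\tag{3.1}$$
for all $x,y$ at level $0$.

Condition on both paths up to their hitting times of a level $k\le N$. They have used only the environment below level $k$. The event (3.1) for their continuations uses only levels $\ge k$, and it implies $Y_N\le Y_k+\lambda$. So the stopping levels $k_0=0$, $k_{i+1}=\min\{k:Y_k>Y_{k_i}+\lambda\}$ satisfy
$$\mathbb P^{0,0}(k_i\le N)\le(1-c_0)^i.$$

Let $R=N^{(1-b)/d}$. Outside an event of probability $CNe^{-cR}$, the first $N$ pieces of both walks have radius at most $R$. Each interval $[T_k,T_{k+1})$ lies in one piece, so then $Y_{k+1}-Y_k\le CR^d$ for $k<N$. If also $k_i>N$, it follows that $Y_N\le CiN^{1-b}$. Taking $i=\lceil N^{b/2}\rceil$ gives
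$$\mathbb P^{0,0}(Y_N>CN^{1-b/2})\le Ce^{-N^c}.$$
With the second moment bound, this gives $E(I_N-CN^{1-b/2})_+\le CN^de^{-N^c/2}$. Markov's inequality completes the proof. ∎

Fix integers $1\le m,R\le N$ and a function $f:\mathbb Z^d\to[0,1]$. We treat two cases together.

- *Time case:* $S=m$, and $u_\omega(t,z)=E^z_\omega f(X_{m-t})$ for $t\le m$.
- *Level case:* $S=T_m$, and $u_\omega(t,z)=E^z_\omega f(X_{T_m})$ for $z_1\le m$. This does not depend on $t$.

Define $\hat u$ in the same way, with $\hat{\mathbb E}^z$ in place of $E^z_\omega$. Let
$$g(t,z)=\max|\hat u(t+s,z+y)-\hat u(t,z)|,$$
where the maximum is over $(s,y)\in\mathbb L$ with $0\le s\le R^2$ and $|y|\le R^2$ for which the first term is defined. With $\Lambda=[-N^2,N^2]^d\cap\mathbb Z^d$, set
$$V_z=\sum_tP_\omega(H_z=t<S)\,g(t,z),\qquad V=\Big(\sum_{z\in\Lambda}V_z^2\Big)^{1/2}.$$
Note that $V\le CN^d$. Let $\eta=Ne^{-cR}$ in the level case, and $\eta=Ne^{-cR}+\mathbb P(\tau_R>R^2)$ in the time case, with $c$ small enough.

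**Lemma 3.2.** For all $p\ge2$, with $C$ independent of $p$,
$$\|E_\omega f(X_S)-\mathbb Ef(X_S)\|_p\le Cp^2\big(\|V\|_p+N^d\eta^{1/p}\big).$$

*Proof.* Write $U=E_\omega f(X_S)$. The annealed probability of leaving $\Lambda$ by time $S$ is at most $C\eta$. Hence $\|U-E[U\mid\omega|_\Lambda]\|_p\le C\eta^{1/p}$.

Order $\Lambda$ so that levels are nondecreasing. Let $\mathcal G_z$ be generated by the environment at $z$ and the earlier sites, and $\mathcal G_{z-}$ by the earlier sites alone. We estimate the martingale differences
$$\mathsf m_z=E[U\mid\mathcal G_z]-E[U\mid\mathcal G_{z-}].$$

Fix $z$. Put $\mathcal F=\mathcal F_{z_1+R}\supset\mathcal G_z$, and let $\rho$ be the first time the level is at least $z_1+R$. Define
$$q_t=P_\omega(H_z=t<S),\qquad q'_t=P_\omega(H_z=t<S\wedge\rho).$$
Neither depends on $\omega(z,\cdot)$, and $q'_t$ is $\mathcal F$-measurable. By the Markov property at $H_z$, $U$ equals $W+W'$ plus a term not depending on $\omega(z,\cdot)$, where
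$$W=\sum_tq'_t\,(u_\omega-\hat u)(t,z),\qquad W'=\sum_t(q_t-q'_t)\,(u_\omega-\hat u)(t,z).$$

If $\rho\le H_z<S$, the walk descends $R$ levels within one of its first $N$ pieces. Therefore $E|W'|\le C\eta$.

For a walk from $z$, the level at time $\tau_R$ is at least $z_1+R$. By (F1),
$$E[u_\omega(t,z)\mid\mathcal F]=\mathbb E^z[\hat u(t+s,X_s)\mid\mathcal F],$$
where $s=\tau_R\wedge(m-t)$ in the time case and $s=\tau_R\wedge T_m$ in the level case. We have $|\hat u(t+s,X_s)-\hat u(t,z)|\le g(t,z)$ outside an event $\mathcal E$. In the time case $\mathcal E=\{\tau_R>R^2\}$, and in the level case $\mathcal E=\{\max_{j\le\tau_R}|X_j-z|>R^2\}$. In both cases $\mathbb P^z(\mathcal E)\le C\eta$. Thus
$$|E[W\mid\mathcal F]|\le V_z+\mathbb P^z(\mathcal E\mid\mathcal F).$$
Since $V_z$ does not depend on $\omega(z,\cdot)$, we conclude that
$$|\mathsf m_z|\le2E[V_z\mid\mathcal G_z]+\epsilon_z,\qquad0\le\epsilon_z\le4,\quad E\epsilon_z\le C\eta.$$

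Burkholder's inequality gives $\|\sum\mathsf m_z\|_p\le Cp\|(\sum\mathsf m_z^2)^{1/2}\|_p$. Jensen's inequality and the dual form of Doob's maximal inequality give
$$\Big\|\sum_zE[V_z\mid\mathcal G_z]^2\Big\|_{p/2}\le\Big\|\sum_zE[V_z^2\mid\mathcal G_z]\Big\|_{p/2}\le\frac p2\|V^2\|_{p/2}.$$
Finally, $\|(\sum\epsilon_z^2)^{1/2}\|_p\le CN^d\eta^{1/p}$. ∎

## 4. Proof of Theorem 1

### An annealed local limit theorem

Let $\varphi_t$ be the centred Gaussian density with covariance $t\Sigma$. The gradient of $\varphi_t(x-tv)$ in $(t,x)$ is $O(t^{-(d+1)/2})$.

**Lemma 4.1.** For $\varepsilon>0$, uniformly in $(t,x)\in\mathbb L$ with $t\ge1$,
$$\hat{\mathbb P}(X_t=x)=2\varphi_t(x-tv)+O(t^{-(d+1)/2+\varepsilon}).$$
The same holds for $\mathbb P$.

*Proof.* Under $\hat{\mathbb P}$, the vector $(\tau_1,X_{\tau_1})$ lies in $\mathbb L$. It takes each of the values $(1,e_1)$, $(3,e_1)$, $(4,2e_1)$ and $(2,e_1+e_j)$, $j\ge2$, with positive probability. Their differences generate $\mathbb L$, which has index $2$. The lattice local limit theorem [BR, Theorem 22.1] therefore gives, uniformly on $\mathbb L$,
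$$\hat{\mathbb P}(\tau_k=t,X_{\tau_k}=x)=2\psi_k(t-k\mu,x-tv)+O(k^{-(d+2)/2}).$$
Here $\psi_k$ is the centred Gaussian density whose covariance is $k$ times that of $(\tau_1,X_{\tau_1}-\tau_1v)$.

Let $\mathcal U(t,x)$ be the sum of the left side over $k\ge0$. By (F2), the indices with $|k-t/\mu|>t^{1/2+\varepsilon}$ contribute less than any power of $t$. For each other index, replacing $\psi_k$ by $\psi_{t/\mu}$ costs $O(t^{-(d+2)/2+\varepsilon})$. The function $\psi_{t/\mu}(\cdot,x-tv)$ is unimodal with maximum $O(t^{-(d+1)/2})$, so its Riemann sum can be replaced by its integral with an error of that order. Thus
$$\mathcal U(t,x)=2\mu^{-1}\varphi_t(x-tv)+O(t^{-(d+1)/2+2\varepsilon}).$$

Decomposing at the last regeneration gives
$$\hat{\mathbb P}(X_t=x)=\sum_{s,y}\mathcal U(t-s,x-y)\,\hat{\mathbb P}(\tau_1>s,X_s=y).$$
The weights $\hat{\mathbb P}(\tau_1>s,X_s=y)$ have total mass $\mu$, and those with $s>t^\varepsilon$ have mass less than any power of $t$. Since $\varepsilon$ is arbitrary, the gradient bound proves the claim. For $\mathbb P$, condition on $(\tau_1,X_{\tau_1})$ and argue in the same way. ∎

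### Conventions

Write $Y\prec y$ if $P(|Y|>n^\varepsilon y)\le C_{\varepsilon,q}n^{-q}$ for all $\varepsilon,q>0$, uniformly in the parameters of $Y$. Call $Y$ *negligible* if $Y\prec n^{-q}$ for every $q$. Polynomially many such bounds can be used simultaneously.

Let $p_t(x)=P_\omega(X_t=x)$. We use the time case of Lemma 3.2 with $N=n$ and $R=\lceil n^\zeta\rceil$, where $\zeta>0$ is arbitrarily small. In a factor $R^C$, the exponent will never depend on $\zeta$. Since $\eta$ is negligible and $V\le Cn^d$, taking large fixed $p$ shows that for deterministic $y\ge n^{-C}$,
$$V\prec R^Cy\text{ for every small }\zeta\quad\Longrightarrow\quad E_\omega f(X_m)-\mathbb Ef(X_m)\prec y.\tag{4.1}$$
By (2.2) and Markov's inequality, for $0\le t\le n$,
$$\hat{\mathbb P}(|X_t-tv|>R\sqrt{t+1})\quad\text{and}\quad P^y_\omega(|X_t-y-tv|>R\sqrt{t+1})\quad\text{are negligible.}\tag{4.2}$$
For $t<m$ we also have
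$$g(t,z)\prec R^C(m-t)^{-(d+1)/2}\sum_xf(x),\qquad g(t,z)\prec R^C(m-t)^{-1/2}.\tag{4.3}$$
Both bounds are trivial when $m-t\le2R^2$. Otherwise the two annealed laws being compared have the same parity, and by Lemma 4.1 they differ pointwise by $\prec R^2(m-t)^{-(d+1)/2}$. This gives the first bound. Summing over the region allowed by (4.2) gives the second.

### Proof of (b)

Fix $\delta\in(0,1/2)$ and let $r=\lceil n^\delta\rceil$. For $\theta\ge0$, consider the statement
$$\mathrm H(\theta):\qquad P_\omega(|X_m-x|\le r)\prec n^\theta r^dm^{-d/2}\quad\text{uniformly in }1\le m\le n,\ x\in\mathbb Z^d.$$
It is trivial for $\theta=d/2$. We show that $\mathrm H(\theta)$ implies $\mathrm H((\theta-2\gamma\delta)_+)$.

We may assume $m\ge r^2$. Take $f(y)=\min\{1,(2-|y-x|/r)_+\}$. Lemma 4.1 gives $\mathbb Ef(X_m)\le Cr^dm^{-d/2}$. Since $f$ is $1/r$-Lipschitz, $g\le2R^2/r$. Combining this with (4.3),
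$$g(t,z)\prec R^Cr^d(m-t+r^2)^{-(d+1)/2}.\tag{4.4}$$
By (4.2), $g(t,z)$ is negligible unless
$$|z+(m-t)v-x|\le R^3(m-t+r^2)^{1/2}.\tag{4.5}$$

Partition the times $0\le t<m$ into the intervals
$$J_\sigma=\{t:\sigma/2<m-t+r^2\le\sigma\},\qquad\sigma=2r^2,4r^2,\dots$$
For a nonempty $J_\sigma$, put $t_0=\min J_\sigma$ if $\sigma\le m/2$, and $t_0=0$ otherwise. In both cases $J_\sigma\subset[t_0,t_0+2\sigma]$. By the Markov property, the contribution of $J_\sigma$ to $V_z$ is at most
$$\sum_yp_{t_0}(y)\sum_{t\in J_\sigma}P^y_\omega(H_z=t-t_0)\,g(t,z).\tag{4.6}$$

By (4.2) and (4.5), we may restrict to $y$ with $|y+(m-t_0)v-x|\le2R^3\sqrt\sigma$. The $p_{t_0}$-mass of these sites is
$$\prec R^Cn^\theta(\sigma/m)^{d/2}.$$
This is trivial if $\sigma>m/2$. Otherwise $t_0\ge m/2$, and we cover the sites by boxes of radius $r$ and apply $\mathrm H(\theta)$.

Since $\sigma\ge n^{2\delta}$, Lemma 3.1 with $N=2\sigma+1$ gives
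$$\Big(\sum_zP^y_\omega(H_z\le2\sigma)^2\Big)^{1/2}\prec\sigma^{1/2-\gamma}.$$
By (4.4) and Minkowski's inequality, the $\ell^2$ norm in $z$ of (4.6) is
$$\prec R^C\cdot n^\theta(\sigma/m)^{d/2}\cdot r^d\sigma^{-(d+1)/2}\cdot\sigma^{1/2-\gamma}=R^Cn^\theta r^dm^{-d/2}\sigma^{-\gamma}.$$
Summing over $\sigma$ gives $V\prec R^Cn^{\theta-2\gamma\delta}r^dm^{-d/2}$. Now (4.1) proves the implication.

Finitely many iterations give $\mathrm H(0)$. Since $\delta$ is arbitrary,
$$\max_xp_t(x)\prec(t+1)^{-d/2}\qquad(0\le t\le n).\tag{4.7}$$
This proves (b). ∎

### Proof of (a)

Take $m=n$ and any $f:\mathbb Z^d\to[0,1]$. By (4.2), $p_t(z)$ is negligible unless $t$ belongs to
$$\mathcal T_z=\{t:|z-tv|\le R\sqrt{t+1}\}.$$
If $t,t'\in\mathcal T_z$, the triangle inequality gives $|\sqrt{t+1}-\sqrt{t'+1}|\le R/|v|$. Hence $\sum_{t\in\mathcal T_z}(t+1)^{-1/2}\le CR$.

Use $P_\omega(H_z=t)\le p_t(z)$ and apply Cauchy–Schwarz with these weights. Up to a negligible term,
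$$V^2\le CR\sum_{t<n}(t+1)^{1/2}\sum_zp_t(z)^2g(t,z)^2.$$
By (4.3) and (4.7),
$$V^2\prec R^C\sum_{t<n}\frac{(t+1)^{(1-d)/2}}{n-t}\prec R^Cn^{-2\alpha_d}.$$
So (4.1) gives $E_\omega f(X_n)-\mathbb Ef(X_n)\prec n^{-\alpha_d}$, uniformly in deterministic $f$.

The sets in $\mathcal C$ have only polynomially many traces on $[-n,n]^d\cap\mathbb Z^d$. Therefore
$$\sup_{G\in\mathcal C}|P_\omega(X_n\in G)-\mathbb P(X_n\in G)|\prec n^{-\alpha_d}.$$
By Lemma 4.1 and (2.2), $\mathbb P(X_n\in G)$ differs by $\prec n^{-1/2}$ from the sum of $2\varphi_n(x-nv)$ over $x\in G$ with $(n,x)\in\mathbb L$. This Riemann sum differs from $\int_G\varphi_n(x-nv)\,dx$ by $O(n^{-1/2})$, because $\partial G$ lies in at most $2d$ hyperplanes. ∎

### Proof of (c)

The variable $X_n\cdot e_1$ is an integer. The open interval between $\lfloor nv_1\rfloor$ and $\lfloor nv_1\rfloor+1$ thus has quenched mass zero, while its mass under the Gaussian approximation is at least $cn^{-1/2}$. This proves the first claim.

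For the second, let $d=2$ and $0<\beta<1$. Let $(\varsigma_x)$ be independent uniform signs, and set
$$\omega(x,e_1)=\tfrac13,\qquad\omega(x,-e_1)=\tfrac16,\qquad\omega(x,\pm e_2)=\tfrac14(1\pm\beta\varsigma_x).$$
The drift is uniformly positive in all directions near $e_1$, so (T) holds. By symmetry $v=(1/6,0)$. Let $F=E_\omega[X_n\cdot e_2]$.

The horizontal path $\mathsf h_t=X_t\cdot e_1$ is independent of $\omega$. Given $\mathsf h$, the vertical coordinate jumps by $\pm1$ at prescribed times. Two such vertical walks from $0$ are always at even distance, so they cannot cross without meeting. If their signs satisfy $\varsigma\le\varsigma'$, they can therefore be coupled to remain ordered. It follows that
$$\mathbb E[\varsigma_z\,X_n\cdot e_2\mid\mathsf h]\ge0\quad\text{for every }z.$$

Call $t<n$ a *pause* if $\mathsf h_s<\mathsf h_t=\mathsf h_{t+1}<\mathsf h_{s'}$ for all $s<t$ and $s'>t+1$. Since $\mathsf h$ is a biased random walk, each $t$ is a pause with probability at least some $c>0$. Different pauses occur at different levels.

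Suppose $t$ is a pause and $z_1=\mathsf h_t$. Given $\mathsf h$, the vertical displacement before time $t$ is independent of $\varsigma_z$. By vertical translation invariance of the environment at higher levels, so is the displacement after time $t+1$. Hence
$$\mathbb E[\varsigma_z\,X_n\cdot e_2\mid\mathsf h]=\beta\,\mathbb P(X_t=z\mid\mathsf h).$$

Let $Q$ be the set of sites in $[0,n]\times[-C\sqrt n,C\sqrt n]$, with $C$ large. The last two displays and (2.2) give
$$\sum_{z\in Q}E[\varsigma_zF]\ge\beta\sum_{t<n}\mathbb P(t\text{ is a pause},\ X_t\in Q)\ge cn.$$
By Cauchy–Schwarz, $\|F\|_2\ge cn/\sqrt{\#Q}\ge cn^{1/4}$. On the other hand, integrating the distribution function gives
$$|F|\le2n^{1/2+\varepsilon}\Delta_n+nP_\omega(|X_n\cdot e_2|>n^{1/2+\varepsilon}).$$
The last term is negligible. So $\|\Delta_n\|_2\ge cn^{-1/4-\varepsilon}$, and (a) gives the matching upper bound. ∎

## 5. The cost of crossing a block

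A *block* $B=(K,k,w,w')$ consists of an integer scale $K\ge1$, a level $k$, and points $w,w'\in\mathbb R^{d-1}$ with $|w-w'|\le K$. It has three associated sets of sites:

- the *entrance* $\{x_1=k,\ |\pi x-w|\le K\}$;
- the *body* $\{k-K\le x_1<k+K^2,\ |\pi x-w|\le AK\}$;
- the *exit* $\{x_1=k+K^2,\ |\pi x-w'|\le K\}$.

The constant $A\ge4$ is fixed in the next lemma. The *cost* of $B$ is
$$\xi(B)=\max_{x\in\text{entrance}}\ -\log P^x_\omega(\text{the first site visited outside the body is in the exit}).$$
It depends only on the environment in the body. Suppose the exit of each block in a chain is the entrance of the next. By the strong Markov property, the walk then follows the chain with probability at least $\exp(-\sum\xi(B))$.

**Lemma 5.1.** There are $A\ge4$, $a>0$ and $\gamma'\in(0,1)$ such that every block satisfies
$$P(\xi(B)>a)\le Ce^{-K^{\gamma'}}.$$

*Proof.* We may assume that $k=0$ and that $K$ is large. Put
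$$f(y)=(1-|\pi y-w'|/K)_+,\qquad u_\omega(x)=E^x_\omega f(X_{T_{K^2}}),\qquad\bar u=Eu_\omega.$$

Decomposing at the last regeneration level at or below $j$ bounds $\hat{\mathbb E}|X_{T_{j+1}}-X_{T_j}|$ by twice the second moment of the radius of a piece. Hence $\hat u(x)=\hat{\mathbb E}f(x+X_{T_{K^2-x_1}})$ is $C/K$-Lipschitz.

For $-K\le x_1<K^2$, apply the level case of Lemma 3.2 to the walk from $x$, with
$$N=2K^2,\qquad R=\lceil K^{\gamma/2}\rceil,\qquad p=K^{\gamma/4}.$$
Here $V\le CR^2K^{-1}I_N^{1/2}$, with $I_N$ computed in the translated environment. Also $V\le CN^d$. Lemma 3.1 therefore gives $\|V\|_p\le CK^{-\gamma}$. Thus $\|u_\omega(x)-\bar u(x)\|_p\le CK^{-\gamma/2}$, and by Markov's inequality,
$$P\big(|u_\omega(x)-\bar u(x)|>C'K^{-\gamma/2}\big)\le e^{-K^{\gamma/4}}.\tag{5.1}$$

By the annealed invariance principle, $\pi X_{T_{K^2}}/K$ has a nondegenerate Gaussian limit and $\max_{t\le T_{2K^2}}|\pi X_t|/K$ is tight. So $\bar u\ge5c_1$ on the entrance, for some $c_1>0$ independent of $A$. Fix $A$ so large that $\bar u\le c_1$ on the *side*, meaning the sites outside the body, adjacent to it, with level in $[-K,K^2)$.

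The annealed probability of ever descending more than $K$ levels is at most $Ce^{-cK}$. By this and (5.1), outside an event of probability $C\exp(-K^{\gamma/5})$ the following hold:

- $u_\omega\ge4c_1$ on the entrance, and $u_\omega\le2c_1$ on the side;
- from each entrance site, the quenched probability of reaching level $-K-1$ is at most $c_1$.

At level $K^2$ the function $u_\omega$ vanishes off the exit. Stopping the walk when it leaves the body gives, for each entrance site $x$,
$$4c_1\le P^x_\omega(\text{leave through the exit})+2c_1+c_1.$$
Take $a=\log(1/c_1)$ and $\gamma'=\gamma/5$. ∎

The next lemma controls large costs, with a decay rate that grows with $K$.

**Lemma 5.2.** Fix $\beta\in(0,1)$. For large $K$ and all $t\ge K^\beta$,
$$P(\xi(B)>t)\le\exp(-tK^{\beta/4}).$$

*Proof.* Fix an entrance site and translate it to $0$. Then the block starts at level $0$, with $|w|\le K$ and $|w'|\le2K$.

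*Step 1: disjoint tubes.* Let $m=\lfloor K^{\beta/3}\rfloor$, and let $\mathbf e$ be a coordinate unit vector of $\mathbb R^{d-1}$. For $k\ge0$ and $1\le i\le m$, define
$$r(k)=\frac{\sqrt{k+m^4}}{8m},\qquad\chi_i(k)=\frac{k}{K^2}w'+3i\,r(k)\,\mathbf e,$$
$$\mathcal H_i=\{x:x_1\ge0,\ |\pi x-\chi_i(x_1)|\le r(x_1)\}.$$
These tubes are disjoint. Since $4m\,r(K^2)\le K$, their parts below level $K^2$ lie in the body of $B$, and their sections at level $K^2$ lie in its exit. Differentiating $\chi_i$ gives
$$|\chi_i'(k')|\le\frac1{m\,r(k)}\qquad(0\le k\le K^2,\ k'\ge k).\tag{5.2}$$

Fix one tube and drop the index $i$. Its sections are lattice boxes of nondecreasing radius at least $m/8$. In the coordinates $x_2,\dots,x_d$, their centres move by at most $2$ per level. Consequently:

$(\ast)$ From any site of $\mathcal H$, the next level can be reached inside $\mathcal H$ in at most $2d$ steps, none of them downward.

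*Step 2: advancing from an arbitrary site.* Let $h(k)=\lceil(r(k)/16A)^2\rceil$. Call a site $y\in\mathcal H$ at level $k\le K^2$ *good* if
$$P^y_\omega\big(\text{reach level }k+h(k)\text{ while staying in }\mathcal H\cap\{x_1\ge k\}\big)\ge K^{-C_1}.$$
This event is independent of $\mathcal F_k$. We claim that, for a suitable constant $C_1$, it has probability at least $1/2$.

We use a chain of growing blocks that leads away from the boundary of the tube. Write $r=r(k)$. Let $s_0=h_0\ge4A$ be a large fixed integer, and set
$$K_j=\lfloor s_j/2A\rfloor,\qquad s_{j+1}=s_j+K_j,\qquad h_{j+1}=h_j+K_j^2,$$
$$w_j=\pi y+\frac{s_j}r(\chi(k)-\pi y).$$
Let $J$ be the first index with $s_J\ge r/2$. For large $K$ we have $1\le J\le C\log K$, $s_J\le r$ and $K_{J-1}\ge r/16A$. In particular $h_J\ge h(k)$. By induction, $s_j\le h_j\le s_j^2$.

The blocks $B_j=(K_j,k+h_j,w_j,w_{j+1})$, $j<J$, form a chain. A site $x$ in the body or exit of $B_j$ has level in $[k,k+4s_j^2]$. By (5.2),
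$$|\pi x-\chi(x_1)|\le AK_j+(r-s_j)+\frac{4s_j^2}{mr}\le r.$$
So the chain lies in $\mathcal H\cap\{x_1\ge k\}$. By $(\ast)$, its entrance can be reached from $y$ within this set in a bounded number of steps.

The $K_j$ grow geometrically. If $s_0$ is large enough, Lemma 5.1 therefore shows that with probability at least $1/2$, all the $B_j$ have cost at most $a$. The quenched probability in question is then at least $ce^{-aJ}\ge K^{-C_1}$. This proves the claim.

*Step 3: an exponential tail in one tube.* Fix $y_0\in\mathcal H$ at level $0$. Let $M_k$ be the quenched probability that the walk from $y_0$ reaches level $k$ while staying in $\mathcal H$. It is $\mathcal F_k$-measurable and nonincreasing in $k$. By $(\ast)$, $M_{k+1}\ge\kappa^{2d}M_k$.

The quenched law of the arrival site at level $k$, conditioned on staying in $\mathcal H$, is also $\mathcal F_k$-measurable. By Step 2, the mass it gives to good sites has conditional mean at least $1/2$ given $\mathcal F_k$. That mass is thus at least $1/4$ with conditional probability at least $1/3$. With $q=K^{-C_1}/4$, we obtain
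$$P(M_{k+h(k)}\ge qM_k\mid\mathcal F_k)\ge1/3\qquad(k\le K^2).\tag{5.3}$$

Define stopping levels by $k_0=0$ and
$$k_{j+1}=(k_j+h(k_j))\wedge\min\{k>k_j:M_k<qM_{k_j}\},$$
until some $k_j\ge K^2$. In every round, whatever the environment,
$$M_{k_{j+1}}\ge\kappa^{2d}qM_{k_j}\ge K^{-C_2}M_{k_j}.$$

Call a round *complete* if $k_{j+1}=k_j+h(k_j)$. By (5.3), each round is complete with conditional probability at least $1/3$. A complete round multiplies $k_j+m^4$ by at least $1+c/m^2$, so $Cm^2\log K$ complete rounds suffice to reach $K^2$. By comparison with a binomial variable, the probability of needing more than $s$ rounds is at most $e^{-cs}$ whenever $s\ge C'm^2\log K$.

Since $t\ge K^\beta\ge m^3$, we may take $s=\lfloor t/(2C_2\log K)\rfloor$. This gives
$$P(M_{K^2}<e^{-t/2})\le\exp(-ct/\log K).\tag{5.4}$$

*Step 4: independence.* The walk can go from $0$ to the starting site of any tube in $Cm^2$ steps within the body of $B$. Such a path has probability at least $\kappa^{Cm^2}\ge e^{-t/2}$. So the crossing probability from $0$ is below $e^{-t}$ only if the event in (5.4) occurs for all $m$ tubes. These events are independent. A union bound over entrance sites gives
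$$P(\xi(B)>t)\le CK^{d-1}\exp(-cmt/\log K)\le\exp(-tK^{\beta/4}).\qquad∎$$

**Proposition 5.3.** There is $\delta>0$ such that every block of large enough scale $K$ satisfies
$$Ee^{\lambda\xi(B)}\le e^{\lambda(a+1)}\qquad(0\le\lambda\le K^\delta).$$

*Proof.* Take $\beta=\gamma'/2$. Use Lemma 5.1 for $a\le t\le K^\beta$ and Lemma 5.2 for larger $t$. This gives $P(\xi(B)>t)\le C\exp(-tK^{\beta/4})$ for all $t\ge a$. For $\delta=\beta/5$ and $\lambda=K^\delta$, integration gives
$$Ee^{\lambda\xi(B)}\le e^{\lambda a}+C\le e^{\lambda(a+1)}.$$
Jensen's inequality covers smaller $\lambda$. ∎

## 6. Proofs of Theorems 2 and 3

### Proof of Theorem 2

Fix a large integer $K_*$, depending on $\ell$, such that Proposition 5.3 holds for all scales $K\ge K_*$. Let $L$ be a large integer.

*A fan of chains.* For $0\le j\le\lceil d\log_2L\rceil$, *stage* $j$ consists of
$$m_j=\lceil L2^{-j\delta/d}\rceil$$
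blocks of scale $2^jK_*$. List all the scales, with multiplicity, as $K_0\le\dots\le K_{M-1}$. Then $L\le M\le CL$. Put
$$W_i=K_*L+\sum_{i'<i}K_{i'},\qquad k_i=K_*^2L+\sum_{i'<i}K_{i'}^2.$$
If $i$ belongs to stage $j$, then
$$W_i\ge m_jK_i/2,\qquad k_i\ge K_*W_i.\tag{6.1}$$
The first inequality comes from the term $K_*L$ if $j=0$, and from stage $j-1$ otherwise.

For each $u\in[0,1)^{d-1}$, the blocks
$$B_i(u)=(K_i,k_i,W_iu,W_{i+1}u),\qquad0\le i<M,$$
form a chain ending at level $N=k_M\ge L^d$. By (6.1), every site in the body or exit of $B_i(u)$ has $x_1\ge(K_*-2)W_i$ and $|\pi x|\le(1+2A)W_i$. Since $\ell\cdot v>0$, all the chains lie in $\{x\cdot\ell\ge0\}$ if $K_*$ is large.

The entrance of each chain can be reached from $0$ in $CL$ steps within this half-space: take a shortest path, and make the steps with nonnegative $\ell$-component first. Define
$$Z'=P_\omega(X_t\cdot\ell\ge0\text{ for all }t\le T_N).$$
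Then $-\log Z'\le CL+\sum_i\xi(B_i(u))$ for every $u$. Averaging over $u$ gives
$$-\log Z'\le CL+\sum_{i<M}\bar\xi_i,\qquad\bar\xi_i=\int_{[0,1)^{d-1}}\xi(B_i(u))\,du.\tag{6.2}$$

*Exponential moments.* Fix $i$ in stage $j$ and let $n_i=\max\{1,\lfloor W_i/(3AK_i)\rfloor\}$. By (6.1), $n_i\ge m_j/(12A)$. Subdividing the cube gives
$$\bar\xi_i=\int_{[0,1)^{d-1}}\frac1{n_i^{d-1}}\sum_{y\in\{0,\dots,n_i-1\}^{d-1}}\xi\Big(B_i\Big(\frac{u+y}{n_i}\Big)\Big)\,du.$$
For fixed $u$, distinct blocks in this sum have centres at least $3AK_i$ apart. Their bodies are disjoint, so their costs are independent. Jensen's inequality in $u$ and Proposition 5.3 give
$$Ee^{\lambda\bar\xi_i}\le e^{\lambda(a+1)}\qquad\text{for }0\le\lambda\le n_i^{d-1}K_i^\delta.$$
By the choice of $m_j$,
$$n_i^{d-1}K_i^\delta\ge cL^{d-1}2^{-j\delta(d-1)/d}\,2^{j\delta}\ge cL^{d-1}.$$
So the single value $\lambda=cL^{d-1}$ is allowed for every $i$.

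The variable $\bar\xi_i$ depends only on the levels in $[k_i-K_i,k_{i+1})$. For $i\ge1$ this interval lies in $[k_{i-1},k_{i+1})$, because $K_i\le2K_{i-1}\le K_{i-1}^2$. So the variables with even index are independent, as are those with odd index. By Cauchy–Schwarz,
$$E\exp\Big(\frac\lambda2\sum_i\bar\xi_i\Big)\le e^{\lambda(a+1)M/2}.$$
Hence $P(\sum_i\bar\xi_i>(a+2)M)\le e^{-\lambda M/2}\le e^{-cL^d}$. By (6.2), for some constant $C_3$,
$$P(Z'<e^{-C_3L})\le e^{-cL^d}.\tag{6.3}$$

*From level $N$ to infinity.* Let $Z''=P_\omega(X_t\cdot\ell\ge0\text{ for all }t)$. The pieces have exponentially integrable radii, and after the first one their mean $\ell$-displacement is positive. By Chernoff's bound, the $k$-th piece meets $\{x\cdot\ell<0\}$ with annealed probability at most $Ce^{-ck}$. Likewise $\mathbb P(\tau_{\lfloor c'N\rfloor}>T_N)\le Ce^{-cN}$ for small $c'$. Therefore
$$E(Z'-Z'')\le Ce^{-cN}\le Ce^{-cL^d}.$$
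Markov's inequality and (6.3) give
$$P(Z''<\tfrac12e^{-C_3L})\le e^{-cL^d}+Ce^{C_3L-cL^d}.$$
Since $d\ge2$, the theorem follows on rescaling $L$. ∎

### Proof of Theorem 3

These deductions follow the pattern of [S1, Be].

(a) Let $Q$ be the box of radius $\lceil(\log n)^d\rceil$ about $0$. By (F2), the walk leaves $Q$ by time $\tau_1$ with probability at most $Ce^{-c(\log n)^d}$. It remains to bound the probability of staying in $Q$ for $n$ steps.

From any starting point, the quenched expected number of visits to $x$ is at most $1/(\kappa Z(x+e_1))$. By Theorem 2 with $\ell=e_1$, this is at most $\sqrt n$ for all $x\in Q$, outside an event of probability $Ce^{-c(\log n)^d}$. The mean exit time from $Q$ is then at most $\sqrt n\,\#Q$ from every site. By Markov's inequality and the Markov property, the quenched probability of staying for $n$ steps is at most $C\exp(-c\sqrt n/\#Q)$. This proves (a).

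(b) By (a), outside an event of probability $Ce^{-c(\log n)^d}$, each of the first $n+1$ pieces lasts at most $n^{1/4}$ steps. For $k\ge1$, consider the increments
$$X_{\tau_{k+1}}-X_{\tau_k}-(\tau_{k+1}-\tau_k)v,$$
set to zero when $\tau_{k+1}-\tau_k>n^{1/4}$. They are i.i.d., bounded by $2n^{1/4}$, and have mean $o(1)$. By Hoeffding's inequality, their first $n$ partial sums have norm at most $\varepsilon n/2$, outside an event of probability $Cne^{-c\sqrt n}$. Now apply (2.1).

(c) Let $m=\lceil\exp(C_4(\log n)^{1/d})\rceil$, so that $m=o(n)$. By (b), $\mathbb P(|X_m-mv|>\varepsilon m)\le Cn^{-d-2}$ if $C_4$ is large. Markov's inequality and the Borel–Cantelli lemma show that almost surely, for all large $n$,
$$\max_{|x|\le n}P^x_\omega(|X_m-x-mv|>\varepsilon m)\le\varepsilon.$$
Split the first $n$ steps into $\lfloor n/m\rfloor$ intervals of length $m$ and a remainder. The number of intervals whose displacement differs from $mv$ by more than $\varepsilon m$ is dominated by a binomial variable with success probability $\varepsilon$. It is thus at most $2\varepsilon n/m$, outside quenched probability $e^{-cn/m}$. In that case
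$$|X_n-nv|\le\varepsilon n+4\varepsilon n+2m\le6\varepsilon n.$$
Replacing $\varepsilon$ by $\varepsilon/6$ proves (c). ∎

## 7. Directionally transient walks

In this section we do not assume (T). Suppose only that $\mathbb P(X_n\cdot\ell\to\infty)=1$ for some $\ell$. The preprint [OAI, Theorem 1.1 and estimate (5)] establishes the following statement, which we take as an input.

**(O)** Almost surely $X_n/n\to v$, for a deterministic $v\ne0$. After a signed permutation of the coordinates, $v_1>0$ and there is $\beta<1$ such that $P(P_\omega(T_N<D)<N^{-\beta})$ decays faster than every power of $N$.

**Proposition 7.1.** Statement (O) implies (T). Hence, granting [OAI], Theorems 1–3 hold for every directionally transient walk in a uniformly elliptic i.i.d. environment with $d\ge2$.

*Proof.* Let
$$Q=\{-N/2<x_1<N,\ |x_j|<25N^3\text{ for }j\ge2\}.$$
Start the walk at a site with $N/3\le x_1<N$ and $|x_j|<N^3$ for $j\ge2$. By [BDR, GR], (T) holds if the annealed probability of leaving $Q$ elsewhere than at level $N$ decays faster than every power of $N$, uniformly in the starting site.

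*The back.* By (O), outside an event of superpolynomially small probability, every $y\in Q$ satisfies $P^y_\omega(T_{y_1+2N}<D)\ge(2N)^{-\beta}$. To leave through the back, the walk must fail this test at each of at least $N/2$ successive new lowest levels. The quenched probability of this is at most $\exp(-cN^{1-\beta})$.

*The sides.* We use the record argument of [OAI, Section 2]. Fix $e=\pm e_j$ with $j\ge2$. Choose $b\ge1$ so that $Y(x)=x\cdot e+bx_1$ has $Y(v)>0$. Transience in this direction gives $\mathbb P(Y(X_t)\ge0\text{ for all }t)>0$ [SZ]. By the law of large numbers, for large $N$ the event
$$\{Y(X_t)\ge0\text{ for all }t\}\cap\{T_{2N}\le3N/v_1\}$$
has probability at least some $c>0$. It uses only the environment in $\{Y\ge0\}$.

Take $C_5$ large. When $Y(X_t-X_0)$ first exceeds a positive multiple of $C_5N$, the environment in $\{Y\ge Y(X_t)\}$ is unused. With conditional probability at least $c$, the walk therefore rises $2N$ levels, and so leaves $Q$, before passing the next multiple. Leaving through the side in direction $e$ requires passing at least $cN^2$ multiples. This has probability at most $Ce^{-cN^2}$. ∎

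## References

[AN] S. Andres, S. Neukamm, Berry–Esseen theorem and quantitative homogenization for the random conductance model with degenerate conductances. arXiv:1706.09493.

[AP] S. W. Ahn, J. Peterson, Quenched central limit theorem rates of convergence for one-dimensional random walks in random environments. arXiv:1704.03020.

[AP2] S. W. Ahn, J. Peterson, Optimal rates of convergence for quenched central limit theorem rates for hitting times of one-dimensional random walks in random environments. arXiv:2001.11522.

[BCR] N. Berger, M. Cohen, R. Rosenthal, Local limit theorem and equivalence of dynamic and static points of view for certain ballistic random walks in i.i.d. environments. *Ann. Probab.* 44 (2016).

[BDR] N. Berger, A. Drewitz, A. F. Ramírez, Effective polynomial ballisticity conditions for random walk in random environment. *Comm. Pure Appl. Math.* 67 (2014).

[Be] N. Berger, Slowdown estimates for ballistic random walk in random environment. *J. Eur. Math. Soc.* 14 (2012).

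[BR] R. N. Bhattacharya, R. Ranga Rao, *Normal Approximation and Asymptotic Expansions*. Wiley, 1976.

[BS] E. Bolthausen, A.-S. Sznitman, On the static and dynamic points of view for certain random walks in random environment. *Methods Appl. Anal.* 9 (2002).

[BZ] N. Berger, O. Zeitouni, A quenched invariance principle for certain ballistic random walks in i.i.d. environments. In *In and Out of Equilibrium 2*, Birkhäuser, 2008.

[DR] A. Drewitz, A. F. Ramírez, Quenched exit estimates and ballisticity conditions for higher-dimensional random walk in random environment. *Ann. Probab.* 40 (2012).

[GP] X. Guo, J. Peterson, Berry–Esseen estimates for regenerative processes under weak moment assumptions. arXiv:1708.07162.

[GR] E. Guerra, A. F. Ramírez, A proof of Sznitman's conjecture about ballistic RWRE. *Comm. Pure Appl. Math.* 73 (2020).

[Ke] H. Kesten, Aspects of first passage percolation. *Lecture Notes in Math.* 1180, Springer, 1986.

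[Mo] J.-C. Mourrat, A quantitative central limit theorem for the random walk among random conductances. *Electron. J. Probab.* 17 (2012).

[OAI] OpenAI, Directional transience implies ballisticity. Preprint, 23 September 2026, github.com/openai/math.

[Pe] T. Peretz, Environment viewed from the particle and slowdown for ballistic RWRE in low dimensions. arXiv:2204.12238.

[RS] F. Rassoul-Agha, T. Seppäläinen, Almost sure functional central limit theorem for ballistic random walk in random environment. *Ann. Inst. H. Poincaré Probab. Statist.* 45 (2009).

[S1] A.-S. Sznitman, Slowdown estimates and central limit theorem for random walks in random environment. *J. Eur. Math. Soc.* 2 (2000).

[S2] A.-S. Sznitman, On a class of transient random walks in random environment. *Ann. Probab.* 29 (2001).

[S3] A.-S. Sznitman, An effective criterion for ballistic behavior of random walks in random environment. *Probab. Theory Related Fields* 122 (2002).

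[SZ] A.-S. Sznitman, M. Zerner, A law of large numbers for random walks in random environment. *Ann. Probab.* 27 (1999).
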